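\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle{#1}\rangle}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Dcal}{\mathcal{D}}

\begin{document}
\numberwithin{equation}{section}

\title[Anomalous dissipation under smooth steady forcing]{Anomalous dissipation under smooth steady forcing and optimality of the Doering--Foias bound for the incompressible Navier--Stokes equations}
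\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{76D05, 76D06, 76F02, 35Q30}
\keywords{Navier--Stokes equations, mean bounds, stationary statistical solutions, anomalous dissipation, zeroth law of turbulence}

\begin{abstract}
Doering and Foias proved that the mean energy dissipation rate of a body-forced flow is, at small viscosity, at most of the order of the cube of the velocity. We prove that this order is attained under smooth, time-independent forcing. In every three-dimensional domain and for every small viscosity, we construct a smooth steady solution of the Navier--Stokes equations. As the viscosity vanishes, the velocities remain uniformly bounded, the forces converge in $C^\infty$, and the dissipation rate tends to a positive limit. On certain Riemannian three-tori, arbitrarily close to the flat one, we obtain bounded solutions with nonvanishing dissipation for one explicit force, independent of the viscosity. It follows that the optimal bound over stationary statistical solutions has the Doering--Foias scaling, and that no choice of auxiliary functional improves this scaling uniformly over bounded families of smooth forces.
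\end{abstract}

\maketitle

\section{Introduction}

This article shows that the classical upper bound on the mean energy dissipation of a three-dimensional flow, driven by a smooth steady force, has the correct order of magnitude as the viscosity tends to zero.

Bounds on mean quantities of an evolution equation $u_t=F(u)$ are commonly derived from auxiliary functionals. Tobasco, Goluskin and Doering \cite{TGD} showed that this method loses nothing in finite dimensions. Rosa and Temam \cite{RT} carried their theorem over to the Navier--Stokes equations, in the form
\begin{equation}\label{minimax}
 \max_{\mu}\int_K\phi\;\rmd\mu=\inf_{\Psi}\max_{u\in K}\left\{\phi(u)+\av{F(u),\Psi'(u)}\right\}.
\end{equation}
Here $\mu$ runs over the weak stationary statistical solutions carried by a compact set $K$, and $\Psi$ over the cylindrical functionals. Formula \eqref{minimax} identifies the best possible bound. It does not say how large that bound is at high Reynolds number.

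The central case is that of the mean dissipation rate $D$. If $U$ is the root-mean-square $L^2$ norm of the velocity and $\nu$ is the viscosity, Doering and Foias \cite{DF} proved that
\begin{equation}\label{dfbound}
 D\leq c_1\nu U^2+c_2U^3,
\end{equation}
with constants that depend only on the shape of the force. Their proof uses just the energy and one linear functional. Functionals of higher degree are known to outperform the energy in stability problems \cite{FGC, DCG}, so it is natural to ask whether they could replace $c_2$ by a factor tending to zero with $\nu$. The \emph{zeroth law of turbulence}, according to which $D/U^3$ stays away from zero \cite{Frisch}, predicts that they cannot. To confirm this, one has to produce stationary statistical solutions with bounded energy and nonvanishing dissipation, under a force that acts only on large scales.

The closest results known to us use forces of limited regularity. Bru\`e and De~Lellis \cite{BD} obtained anomalous dissipation on a finite time interval, with time-dependent forces bounded in $C^\alpha$, $\alpha<1$; see also \cite{BCCDS}. Johansson and Sorella \cite{JS} obtained it, again in finite time, with time-independent H\"older forces. Cheskidov \cite{Ch} saturated \eqref{dfbound} for long-time averages, with time-periodic H\"older forces. In these works the force depends on $\nu$ and stirs a planar flow at arbitrarily small scales, and that flow mixes the third velocity component.

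We construct steady solutions $\bfu_\nu$, with steady forces $\bff_\nu$, such that
\begin{equation}\label{mainintro}
 \bff_\nu\to\bff\ \text{ in } C^\infty,\qquad \sup_\nu\|\bfu_\nu\|_{L^\infty}<\infty,\qquad \nu\|\nabla\bfu_\nu\|_{L^2}^2\to D_0>0.
\end{equation}
Since the forces converge with all their derivatives, the small scales must be sustained by the nonlinearity.

The mechanism is the following. A swirling flow along nested tori can amplify thin shear layers parallel to the tori, at a rate independent of their thickness. For layers of thickness $\sqrt\nu$, viscosity balances this growth. Their self-interaction is then of order one, and is governed by a parabolic system in which the position along the mean streamline plays the role of time. This system has periodic solutions of small amplitude, independent of $\nu$, and these dissipate energy at a rate of order one. We correct them to all orders in $\sqrt\nu$. Each correction meets two solvability conditions. To satisfy both, we let the layers spiral around the symmetry axis, so that the mean swirl controls their frequency as well as their growth rate.

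Several ingredients are known. The amplification is a short-wave instability in the sense of Lifschitz and Hameiri \cite{LH} and Friedlander and Vishik \cite{FV}. Short vortices held at marginal stability by a mean flow occur in the asymptotic theory of Hall and Lakin \cite{HL}, and large single-phase oscillations in the work of Cheverry \cite{Che}. The bifurcation argument is that of Crandall and Rabinowitz \cite{CR}. Leaving a sufficiently regular remainder in the force is familiar from blow-up constructions such as \cite{CMZ}. As we recall it, the forced Navier--Stokes blow-up announced by OpenAI in 2026 also combines that device with waves amplified by a swirling flow. We use no result from these works.

Three limitations should be stated. In flat space our force still depends on $\nu$, by an amount of order $\nu^{1/2-}$ in every $C^n$ norm; we remove this dependence only on a curved torus. We make no claim that the solutions are stable or typical, which is immaterial for \eqref{minimax}. Finally, the energy passes directly to the scale $\sqrt\nu$, so the solutions converge only weakly and do not have a Kolmogorov spectrum.

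Our main results are these:
\begin{enumerate}
 \item We prove \eqref{mainintro}, for all small $\nu$, with solutions and forces supported in any given ball (Theorem \ref{thmflat});
 \item We obtain bounded steady solutions with nonvanishing dissipation for a single smooth force, independent of time and viscosity, on Riemannian tori arbitrarily close to the flat one (Theorem \ref{thmfixed});
 \item We deduce that \eqref{dfbound} is optimal in order of magnitude, for no-slip and for periodic boundary conditions, and that no auxiliary functional improves it (Theorem \ref{thmoptimal} and Corollary \ref{corminimax}).
\end{enumerate}

\section{Mathematical framework}

\subsection{Stationary statistical solutions}\label{secsss}

Let $\TT=\RR/2\pi\mathbb Z$. We consider
\begin{equation}\label{nse}
 \partial_t\bfu-\nu\Delta\bfu+(\bfu\cdot\nabla)\bfu+\nabla p=\bff,\qquad\nabla\cdot\bfu=0,
\end{equation}
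either on a smooth bounded domain $\Omega\subset\RR^3$, with $\bfu=0$ on $\partial\Omega$, or on $\Omega=\TT^3$, with fields of zero mean. The force is smooth and independent of time. We do not ask it to be divergence free, since its gradient part only changes the pressure. The norm and inner product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$. We write \eqref{nse} as $\bfu_t=\bfF(\bfu)$ in the usual space $H$ of square-integrable solenoidal fields.

For the definition of a \textbf{Foias--Prodi stationary statistical solution} we refer to \cite{FMRT, FRT, RT}. We use only the following facts, from \cite[Chapter IV]{FMRT}. Such a solution is a probability measure $\mu$ with bounded support in $H$. It satisfies
\begin{equation}\label{liouville}
 \int_H\av{\bfF(\bfu),\Psi'(\bfu)}\;\rmd\mu(\bfu)=0
\end{equation}
for every cylindrical test functional $\Psi$, and
\begin{equation}\label{meanenergy}
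 D(\mu):=\nu\int_H\|\nabla\bfu\|^2\;\rmd\mu(\bfu)\leq\int_H(\bff,\bfu)\;\rmd\mu(\bfu).
\end{equation}
The Dirac measure at a smooth steady solution is an example. We set $U(\mu)^2=\int_H\|\bfu\|^2\,\rmd\mu(\bfu)$.

\subsection{Spaces of profiles}

For a function $h$ of $(s,Y)\in\TT^2$, let $\av{h}$ be its mean in $Y$ and let $\widetilde h=h-\av{h}$. On functions with $\av h=0$, we denote by $\partial_Y^{-1}$ the primitive with zero mean in $Y$. The symbol $\oint$ stands for integration in $s$ over $\TT$.

Let $Z$ be the space of real scalar or $\RR^2$-valued functions $h\in H^2(\TT^2)$ with $\av h=0$. For $0\leq\eps\leq1$, let $X_\eps$ be the subspace on which the norm
\[
 \|h\|_{X_\eps}=\|\partial_sh\|_{H^2}+\|\partial_Y^2h\|_{H^2}+\|\eps^2\partial_s^2h\|_{H^2}
\]
is finite. This norm controls the $H^3$ norm, uniformly in $\eps$. Fourier series show that the identity and $\partial_Y$ are compact from $X_0$ to $Z$. Recall also that $H^2(\TT^2)$ and $H^3(\TT^2)$ are algebras of bounded functions.

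\section{Mathematical background}

\subsection{Periodic parabolic estimates}

\begin{lem}\label{lemparabolic}
Let $b_1,\dots,b_4$ be smooth functions of $s\in\TT$, with $b_1,b_2>0$, and let
\[
 \mathcal E_\eps=b_1\partial_Y^2+\eps^2(b_2\partial_s^2+b_3\partial_s+b_4).
\]
For all sufficiently small $\eps\geq0$, the operator $\partial_s-\mathcal E_\eps$ is an isomorphism from $X_\eps$ onto $Z$, with inverse bounded uniformly in $\eps$. Moreover, $\mathcal E_\eps$ is invertible on functions with $\av h=0$, and
\begin{equation}\label{elliptic}
 \|\partial_Y^2h\|_{H^n}+\|\eps^2\partial_s^2h\|_{H^n}\leq C_n\|\mathcal E_\eps h\|_{H^n},\qquad n\geq0.
\end{equation}
\end{lem}

\begin{proof}
Let $h$ be smooth with $\av h=0$, so that $\|h\|\leq\|\partial_Yh\|$. Put $e=\|\partial_Yh\|^2+\eps^2\|\partial_sh\|^2$. For small $\eps$, integration by parts gives
\begin{gather*}
 e\leq -C(\mathcal E_\eps h,h),\qquad |(\partial_sh,\mathcal E_\eps h)|\leq Ce,\\
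 \|\partial_Y^2h\|^2+\|\eps^2\partial_s^2h\|^2\leq C\|\mathcal E_\eps h\|^2+Ce.
\end{gather*}
Since $(\partial_sh,h)=0$, the first inequality bounds $e$ by $C\|\mathcal E_\eps h\|^2$, and also by $C\|(\partial_s-\mathcal E_\eps)h\|^2$. The second then gives
\[
 \|\partial_sh\|^2+\|\mathcal E_\eps h\|^2\leq C\|(\partial_s-\mathcal E_\eps)h\|^2,
\]
and the third completes both estimates in $L^2$. The estimates for derivatives follow by induction. Indeed, $\partial_Y$ commutes with $\mathcal E_\eps$, while $[\partial_s,\mathcal E_\eps]$ has the same form as $\mathcal E_\eps$ and is controlled by the preceding step. On each harmonic $e^{ijY}$, $j\neq0$, the two operators are injective and of index zero on the circle. This gives surjectivity.
\end{proof}

\subsection{Quadratic equations in Banach spaces}

\begin{lem}\label{lemquadratic}
Let $T$ be an isomorphism between Banach spaces and let $Q$ be bilinear, with $\|T^{-1}\|\leq K$ and $\|Q\|\leq K$. If $\|h\|\leq1/(8K^3)$, then $h+Tx+Q(x,x)=0$ has a solution with $\|x\|\leq2K\|h\|$.
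\end{lem}

\begin{proof}
The map $x\mapsto-T^{-1}(h+Q(x,x))$ is a contraction of the closed ball of radius $2K\|h\|$.
\end{proof}

\section{A neutral short wave}\label{secneutral}

Both constructions rest on the same linear problem. Let $G$ and $R$ be functions of $s\in\TT$ such that
\begin{equation}\label{hypGR}
 \begin{gathered}
 G \text{ and } R \text{ are smooth, positive and even,}\\
 (1/G)' \text{ and } (1/R)' \text{ are linearly independent.}
 \end{gathered}
\end{equation}
The two derivatives are odd, so there is a smooth odd function $\gamma$ with
\begin{equation}\label{defgamma}
 -\oint(1/R)'\gamma=\oint(1/G)'\gamma=1.
\end{equation}
By parity, $\oint\gamma/R=0$. For a real function $\Gamma(s)$, set
\[
 M[\Gamma]=-\begin{pmatrix}0&(1/R)'\,\Gamma\\ \Gamma'/G&0\end{pmatrix}.
\]
The monodromy matrix of $x'=M[\tau\gamma]x$ has determinant one. It equals $I+\tau K(\tau)$, where $K$ is smooth and, by \eqref{defgamma},
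\[
 K(0)=\oint M[\gamma]=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
For small $\tau$, its eigenvalues are therefore $e^{\pm\sigma(\tau)}$, with $\sigma$ real, smooth, and $\sigma(\tau)=\tau+O(\tau^2)$. We fix $\tau>0$ so small that
\begin{equation}\label{choicetau}
 0<\sigma(\tau)<2\tau\sigma'(\tau),
\end{equation}
and we define $\kappa=\sigma(\tau)/\oint GR$.

For $\Gamma$ near $\tau\gamma$, let $e^{\sigma[\Gamma]}$ be the larger Floquet multiplier of $x'=M[\Gamma]x$. Given $\iota\in\{0,1\}$ and $m$ near $1$, consider
\begin{align}
 L_{m,\Gamma}&=m\partial_s+\iota\frac{\Gamma}{R}\partial_Y-\kappa GR\,\partial_Y^2-M[\Gamma],\label{defL}\\
 \Lambda(m,\Gamma)&=\sigma[\Gamma/m]-\frac1m\left(\kappa\oint GR+i\iota\oint\frac\Gamma R\right).\label{defLambda}
\end{align}
Write $L=L_{1,\tau\gamma}$, and notice that $\Lambda(1,\tau\gamma)=0$.

\begin{lem}\label{lemneutral}
The operator $L:X_0\to Z$ is Fredholm of index zero. Its kernel is $\{\operatorname{Re}(z\varphi(s)e^{iY});\ z\in\CC\}$, where $\varphi:\TT\to\CC^2$ is smooth and nonzero, and can be taken real if $\iota=0$.

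Let $c_*=\operatorname{Re}(\varphi e^{iY})$, and let a dot denote the derivative at $(1,\tau\gamma)$ along a smooth curve of pairs $(m,\Gamma)$. If $Lc+\dot Lc_*=0$ for some $c\in X_0$, then $\dot\Lambda=0$.
\end{lem}

\begin{proof}
By Lemma \ref{lemparabolic}, $L$ is a compact perturbation of an isomorphism. On the harmonic $e^{ijY}$, $j\neq0$, the equation $Lc=0$ is an ordinary differential system with Floquet multipliers $\exp((\pm1-j^2)\sigma(\tau))$. The multiplier $1$ occurs only for $j=\pm1$, and is then algebraically simple. This gives the kernel.

Let $\ell_{m,\Gamma}$ be the action of $L_{m,\Gamma}$ on the harmonic $j=1$. It has the simple multiplier $e^{\Lambda(m,\Gamma)}$. Hence there is a smooth family of periodic functions $\varphi_{m,\Gamma}$, equal to $\varphi$ at the base point, with
\[
 \ell_{m,\Gamma}\,\varphi_{m,\Gamma}=-\frac{m\Lambda}{2\pi}\varphi_{m,\Gamma}.
\]
Differentiation gives $\dot\ell\varphi+\ell\dot\varphi=-\dot\Lambda\varphi/2\pi$. By hypothesis, $\dot\ell\varphi$ is in the range of $\ell$. If $\dot\Lambda\neq0$, it follows that $\varphi=\ell\psi$ for some periodic $\psi$. Then $\psi-s\varphi$ solves the homogeneous system, and the multiplier $1$ has a Jordan block. This contradicts its simplicity.
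\end{proof}

We remove the kernel by means of the functional
\[
 N(c)=\int_{\TT^2}c\cdot\overline{\varphi}\,e^{-iY}\;\rmd s\,\rmd Y\in\CC,
\]
which is injective on it.

\section{Anomalous dissipation in Euclidean domains}

\begin{thm}\label{thmflat}
Let $O\subset\RR^3$ be an open ball. There exist smooth vector fields $\bff$ and $\bfv$, constants $D_0,U_0,C>0$, and, for every sufficiently small $\nu>0$, smooth $\bfu_\nu$, $p_\nu$, $\bff_\nu$, all supported in one compact subset of $O$, such that
\[
 -\nu\Delta\bfu_\nu+(\bfu_\nu\cdot\nabla)\bfu_\nu+\nabla p_\nu=\bff_\nu,\qquad\nabla\cdot\bfu_\nu=0,
\]
and such that, as $\nu\to0$,
\begin{enumerate}
 \item $\|\bff_\nu-\bff\|_{C^n}=O(\nu^a)$, for every $n\geq0$ and every $a<1/2$;
 \item $\|\bfu_\nu\|_{L^\infty}+\nu^{1/2}\|\nabla\bfu_\nu\|_{L^\infty}\leq C$;
 \item $\bfu_\nu\rightharpoonup\bfv$ in $L^2$ and $\|\bfu_\nu\|\to U_0$;
 \item $\nu\|\nabla\bfu_\nu\|^2\to D_0=(\bff,\bfv)$.
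\end{enumerate}
\end{thm}

\begin{proof}
A translation and a dilation of space, with a constant rescaling of the viscosity and of the force, carry one ball to another. It therefore suffices to produce supports in some fixed compact set.

\smallskip
\noindent\textbf{Step 1: Coordinates.}

Let $(r,\theta,z)$ be cylindrical coordinates. For $s\in\TT$ and $0<y<2$, put
\[
 r^2=4+2\sqrt{2y}\cos s,\qquad z=\sqrt{2y}\sin s.
\]
The level sets of $y$ are nested tori. The volume element is $\rmd s\,\rmd y\,\rmd\theta$, so the Euclidean metric $(g_{ij})$ has determinant one in the coordinates $(s,y,\theta)$. Its coefficients depend only on $(s,y)$, and $g_{s\theta}=g_{y\theta}=0$. We have
\[
 R:=g_{\theta\theta}=r^2,\qquad G:=g_{ss}=2y\left(\cos^2s+\frac{\sin^2s}{R}\right),\qquad g^{yy}=|\nabla y|^2=GR.
\]
On the torus $y=1/2$, the function $1/G$ takes the values $1,4,1$ at $s=0,\pi/2,\pi$, whereas $1/R$ takes different values at $0$ and $\pi$. Thus \eqref{hypGR} holds there. We take $\gamma,\tau,\kappa,c_*,N$ from Section \ref{secneutral}, with $\iota=1$, and define $\eps$ by
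\[
 \nu=\kappa\eps^2.
\]

A \emph{profile} is a smooth function of $(s,y,Y)$, periodic in $s$ and $Y$. It defines a function in space through the substitution
\begin{equation}\label{phase}
 Y=\frac y\eps+\theta.
\end{equation}
The coordinate derivatives in $s$, $y$, $\theta$ act on profiles as $\partial_s$, $\eps^{-1}\partial_\eps$, $\partial_Y$, respectively, where
\[
 \partial_\eps:=\partial_Y+\eps\partial_y.
\]

\smallskip
\noindent\textbf{Step 2: The velocity and its residual.}

Let $I=\{y;\ |y-1/2|<h\}$, with $h$ small, to be fixed in Step 3. Let $\chi(y)$ be smooth, equal to $1$ on $I$, and compactly supported in $|y-1/2|<2h$. The unknowns are a function $\lambda(y)\in\RR^2$ and a profile $c=(c_1,c_2)$ which satisfies $\av c=0$ and vanishes for $y\notin I$. Set
\[
 \Gamma=\lambda_1(y)\gamma(s)+\lambda_2(y),\qquad\alpha_1=G^{-1}\partial_Y^{-1}c_1,\qquad\alpha_2=R^{-1}\partial_Y^{-1}c_2,
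\]
and define $\bfu$ by its contravariant components
\begin{equation}\label{ansatz}
 u^s=\chi+\partial_\eps\alpha_1,\qquad u^y=-\eps(\partial_s\alpha_1+\partial_Y\alpha_2),\qquad u^\theta=\chi\frac\Gamma R+\partial_\eps\alpha_2.
\end{equation}
Its divergence is $\partial_su^s+\eps^{-1}\partial_\eps u^y+\partial_Yu^\theta=0$.

The covariant components of $(\bfu\cdot\nabla)\bfu-\nu\Delta\bfu$ are
\[
 E_i=u^j\partial_ju_i-\tfrac12(\partial_ig_{jk})u^ju^k-\kappa\eps^2(\Delta\bfu)_i.
\]
Because $u^y$ contains a factor $\eps$, the action of $u^j\partial_j$ on profiles is polynomial in $\eps$. For $y\in I$, its value at $\eps=0$ is
\[
 \mathcal T=\left(1+\frac{c_1}G\right)\partial_s+\left(\frac\Gamma R-\partial_s\alpha_1\right)\partial_Y.
\]
Next, $(\Delta\bfu)_i$ equals $g^{jk}\partial_j\partial_ku_i$ plus terms of lower order, with coefficients depending on $(s,y)$. Hence $\eps^2\Delta$ is also polynomial in $\eps$, with value $GR\,\partial_Y^2$ at $\eps=0$.

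Each $E_i$ is thus a profile, polynomial in $\eps$. Its coefficients are built from $c$ and $\lambda$ by derivatives, by $\partial_Y^{-1}$, by products, and by multiplication by smooth functions of $(s,y)$. The terms without $c$ do not depend on $Y$. Consequently,
\begin{equation}\label{structure}
 \parbox{4.6in}{every term of $\widetilde E_i$ is either linear in $c$ and affine in $\lambda$, or quadratic in $c$ and independent of $\lambda$.}
\end{equation}
At $\eps=0$ and for $y\in I$, we find
\begin{align*}
 E_s&=\mathcal T(G+c_1)-\tfrac12(\partial_sG)\left(1+\frac{c_1}G\right)^2+\tfrac12\partial_s(1/R)\,(\Gamma+c_2)^2-\kappa GR\,\partial_Y^2c_1,\\
 E_\theta&=\mathcal T(\Gamma+c_2)-\kappa GR\,\partial_Y^2c_2.
\end{align*}
The two terms $\pm c_1\partial_sG/G$ in $E_s$ cancel, and so
\begin{equation}\label{leading}
 (\widetilde E_s,\widetilde E_\theta)\big|_{\eps=0}=L(y,\lambda)c+Q_y(c,c).
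\end{equation}
Here $L(y,\lambda)$ is the operator \eqref{defL} with $m=\iota=1$ and with $G,R,\Gamma$ evaluated at $y$. The symmetric bilinear map $Q_y$ is defined by letting $Q_y(c,c)$ be the part with zero mean in $Y$ of
\[
 \frac{c_1}G\partial_sc-(\partial_s\alpha_1)\partial_Yc+\tfrac12\left(\partial_s(1/G)\,c_1^2+\partial_s(1/R)\,c_2^2,\ 0\right).
\]
No derivative in $y$ appears in \eqref{leading}. The map $Q_y$ is bounded from $X_0\times X_0$ to $Z$. Both $L(y,\lambda)$ and $Q_y$ depend smoothly on their parameters, in operator norm.

The means $\av{E_i}$ will go into the force. With a pressure $\eps P$, where $\av P=0$, it remains to solve
\begin{equation}\label{oscillating}
 \widetilde E_s+\eps\partial_sP=0,\qquad\widetilde E_\theta+\eps\partial_YP=0,\qquad\widetilde E_y+\partial_\eps P=0,
\end{equation}
to all orders in $\eps$.

\smallskip
\noindent\textbf{Step 3: The leading order.}

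For a real amplitude $A$, consider the equation $\Phi(y,A,q,\lambda)=0$ for $(q,\lambda)\in X_0\times\RR^2$, where
\[
 \Phi(y,A,q,\lambda)=\big(L(y,\lambda)q+AQ_y(q,q),\ N(q-c_*)\big)\in Z\times\CC.
\]
It holds at $y=1/2$, $A=0$, $q=c_*$, $\lambda=(\tau,0)$. By Lemma \ref{lemneutral}, the derivative in $(q,\lambda)$ at this point has index zero. If $(\dot q,\dot\lambda)$ is in its kernel, the same lemma gives $\dot\Lambda=0$. By \eqref{defLambda}, we have $\operatorname{Im}\dot\Lambda=-\dot\lambda_2\oint1/R$, so $\dot\lambda_2=0$. Then $\dot\Lambda=\sigma'(\tau)\dot\lambda_1$, so $\dot\lambda_1=0$ by \eqref{choicetau}. Finally, $L\dot q=0$ and $N(\dot q)=0$ give $\dot q=0$.

The implicit function theorem now provides $0<h<1/8$, $\delta>0$, and a smooth family of solutions $q(y,A)$, $\lambda(y,A)$, defined in a neighborhood of $\{|y-1/2|\leq2h,\ |A|\leq\delta\}$. The derivative $T(y,A)$ of $\Phi$ in $(q,\lambda)$ is invertible along this family.

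We obtain regularity in $(s,Y)$ by the parameter trick of Angenent \cite{An}. Let $t_\xi$ be the translation by $\xi\in\RR^2$ in $(s,Y)$. Conjugating $\Phi$ by $t_\xi$ only translates smooth coefficients, so the conjugated map is smooth in $\xi$ as well. For small $\xi$, its locally unique zero is $(t_\xi q(y,A),\lambda(y,A))$. Hence $(\xi,y,A)\mapsto t_\xi q(y,A)$ is smooth with values in $X_0$, and $q$ is smooth in all its variables.

It follows that the conjugate of $T(y,A)$ by $t_\xi$, and its inverse, are smooth in $(\xi,y,A)$. Differentiating the inverse yields the following property, for any smooth function $A(y)$ with $|A|\leq\delta$:
\begin{equation}\label{linreg}
 \parbox{4.6in}{if $b$ is a profile on $I$ with $\av b=0$, then $T(y,A(y))^{-1}(b,0)$ is smooth, and each of its derivatives is bounded, uniformly in $y\in I$, by a constant times the supremum over $(s,Y)$ of finitely many derivatives of $b$ at the same $y$.}
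\end{equation}

Put $\varrho(y)=h^2-(y-1/2)^2$, and choose
\[
 A(y)=\delta e^{-1/\varrho(y)}\ \text{ for } y\in I,\qquad A(y)=0\ \text{ otherwise}.
\]
Let $q^0=q(y,A(y))$, $\lambda^0=\lambda(y,A(y))$, and $c^0=Aq^0$. These functions are smooth for $|y-1/2|\leq2h$, and \eqref{leading} vanishes at $(c^0,\lambda^0)$. Since $N(q^0)=N(c_*)\neq0$, the profile $c^0$ is nonzero for every $y\in I$.

\smallskip
\noindent\textbf{Step 4: The higher orders.}

Let $\Mcal$ be the algebra of profiles defined for $y\in I$, each derivative of which is bounded by a constant times some negative power of $\varrho$. It is stable under differentiation, under averaging in $Y$, and under $\partial_Y^{-1}$. It contains $A$ and $A^{-1}\partial_y^nA$, for every $n$. Thus $A\Mcal$ is an ideal of $\Mcal$, stable under the same operations. Its elements extend smoothly by zero outside $I$.

We claim that \eqref{oscillating} has a formal solution on $I$ of the form
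\begin{equation}\label{series}
 c=A\sum_{j\geq0}\eps^jq^j,\qquad\lambda=\sum_{j\geq0}\eps^j\lambda^j(y),\qquad P=A\sum_{j\geq0}\eps^jP^j,
\end{equation}
with all coefficients in $\Mcal$, and with $\av{q^j}=0$ and $\av{P^j}=0$. Insert \eqref{series} in \eqref{oscillating} and divide by $A$. By \eqref{structure}, every term lies in $A\Mcal$ before the division, hence in $\Mcal$ after it.

At order zero, the first two equations hold by Step 3. At order $j\geq1$, together with the normalization $N(q^j)=0$, they read
\[
 T(y,A(y))(q^j,\lambda^j)=(b^j,0).
\]
Here $b^j\in\Mcal$ has zero mean in $Y$ and depends only on coefficients of index less than $j$. By \eqref{linreg}, this determines $q^j,\lambda^j\in\Mcal$. At every order $j\geq0$, the third equation then prescribes $\partial_YP^j$ as a known element of $\Mcal$ with zero mean in $Y$. This determines $P^j\in\Mcal$, and the claim follows by induction.

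\smallskip
\noindent\textbf{Step 5: Truncation.}

The functions $\lambda^j$, $j\geq1$, may be unbounded at the ends of $I$, and must be cut off. Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Put $\zeta_\eps(y)=\zeta(\varrho(y)\log^2\eps)$. For an integer $n\geq2$, take
\[
 c=A\sum_{j=0}^n\eps^jq^j,\qquad\lambda=\lambda^0+\zeta_\eps\sum_{j=1}^n\eps^j\lambda^j,\qquad P=A\sum_{j=0}^n\eps^jP^j.
\]
Define $\bfu$ by \eqref{ansatz}, let $p=\eps P$, and set
\[
 \bff^{n}_\eps=(\bfu\cdot\nabla)\bfu-\nu\Delta\bfu+\nabla p.
\]
These fields are smooth and supported in $|y-1/2|\leq2h$. Let $\bff$ be the field whose covariant components are the means $\av{E_i}$, evaluated at $\eps=0$ and $(c,\lambda)=(c^0,\lambda^0)$. It is smooth and does not depend on $n$ or $\eps$. We estimate $\bff^n_\eps-\bff$ by splitting its profile into the mean in $Y$ and the rest.

Every derivative of the profile $c-c^0$ is $O(\eps)$. On the support of $\zeta_\eps$ we have $\varrho\geq\log^{-2}\eps$, so every derivative of $\lambda-\lambda^0$ is $O(\eps|\log\eps|^C)$, with $C$ depending on $n$ and on the derivative. The mean part of $\bff^n_\eps-\bff$ is therefore $O(\eps|\log\eps|^{C})$ in $C^n$. It does not depend on $Y$, so the substitution \eqref{phase} costs nothing.

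The rest consists of the left-hand sides of \eqref{oscillating}. If $\zeta_\eps$ were replaced by $1$ on $I$, these would equal $\eps^{n+1}$ times polynomials in $\eps$ with coefficients in $A\Mcal$, by Step 4. By \eqref{structure}, the cutoff adds finitely many terms, each the product of a power of $\eps$, an element of $A\Mcal$, and $1-\zeta_\eps$ or one of its derivatives. These terms are supported where $\varrho\leq2\log^{-2}\eps$, and there
\[
 A^{1/2}\leq\delta^{1/2}\exp\left(-\tfrac14\log^2\eps\right).
\]
Since $A^{1/2}\Mcal$ consists of bounded functions, they are smaller than any power of $\eps$, together with all their derivatives. Thus every profile derivative of the rest is $O(\eps^{n+1})$. Under \eqref{phase}, each space derivative costs at most a factor $C/\eps$, so the rest is $O(\eps)$ in $C^n(\RR^3)$.

We conclude that there are numbers $\eps_n$, decreasing strictly to zero, such that
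\begin{equation}\label{diagonal}
 \|\bff^n_\eps-\bff\|_{C^n(\RR^3)}+\|c-c^0\|_{C^2}+\|\lambda-\lambda^0\|_{C^2}\leq\eps^{1-1/n}\qquad\text{for }\eps\leq\eps_n.
\end{equation}
The last two norms are those of profiles. For $\eps_{n+1}<\eps\leq\eps_n$, we define $(\bfu_\nu,p_\nu,\bff_\nu)$ by the truncation of order $n$. This proves (1).

\smallskip
\noindent\textbf{Step 6: Energy and dissipation.}

Property (2) follows from \eqref{ansatz} and \eqref{diagonal}. Moreover, the profile of $(u^s,u^y,u^\theta)$ converges in $C^1$ to
\[
 \left(\chi+\frac{c_1^0}G,\ 0,\ \frac{\chi\Gamma^0+c_2^0}R\right),\qquad\text{where }\Gamma^0=\lambda_1^0\gamma+\lambda_2^0.
\]
A profile with zero mean in $Y$ tends weakly to zero under \eqref{phase}. Hence $\bfu_\nu$ converges weakly to the field $\bfv$ with components $(\chi,0,\chi\Gamma^0/R)$. For a scalar profile, integration in $\theta$ is the same as integration in $Y$. Applied to $|\bfu_\nu|^2$, this shows that $\|\bfu_\nu\|$ has a limit $U_0\geq\|\bfv\|>0$, which proves (3).

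Up to a uniform error $O(\eps)$, the tensor $\eps\nabla\bfu_\nu$ is the product of $\nabla y$ with the $Y$-derivative of the velocity profile. Since $|\nabla y|^2=GR$, we obtain
\[
 \nu\|\nabla\bfu_\nu\|^2\to D_0:=\kappa\int_I\int_{\TT^2}\left(R\,(\partial_Yc_1^0)^2+G\,(\partial_Yc_2^0)^2\right)\rmd s\,\rmd Y\,\rmd y.
\]
This number is positive, because $c^0\neq0$ and $\av{c^0}=0$. Finally, the energy identity $\nu\|\nabla\bfu_\nu\|^2=(\bff_\nu,\bfu_\nu)$ gives $D_0=(\bff,\bfv)$ in the limit.
\end{proof}

\begin{rmk}
The term $\theta$ in \eqref{phase} is what produces $\iota=1$. Without it, $\Lambda$ is real, and the mean swirl cannot remove the whole two-dimensional cokernel of $L$.
\end{rmk}

\begin{rmk}
The theorem has no analogue on $\TT^2$. There, the enstrophy balance of a steady solution gives $\nu\|\Delta\bfu\|^2\leq\|\Delta\bff\|\|\bfu\|$, whence $\nu\|\nabla\bfu\|^2\leq\nu^{1/2}\|\Delta\bff\|^{1/2}\|\bfu\|^{3/2}$; see \cite{AD}.
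\end{rmk}

\section{Anomalous dissipation with a fixed force}

When the invariant tori are all isometric, the slow variable $y$ disappears, and the equations can be solved for a prescribed force. For $0<\eta<1$, we endow $\TT^3$, with coordinates $(s,y,\theta)$, with the metric
\begin{equation}\label{metric}
 g_\eta=G\,\rmd s^2+\frac{\rmd y^2}{GR}+R\,\rmd\theta^2,\qquad\frac1G=1+\eta\cos2s,\qquad\frac1R=1+\eta\cos s.
\end{equation}
It tends to the flat metric as $\eta\to0$. We identify vectors with covectors, and let $S(\bfu)$ be the symmetric part of $\nabla\bfu$. The steady Navier--Stokes equations, in the form given by Ebin and Marsden \cite{EM}, are
\begin{equation}\label{nsemanifold}
 \nabla_\bfu\bfu-2\nu\operatorname{div}S(\bfu)+\nabla p=\bff,\qquad\operatorname{div}\bfu=0.
\end{equation}
The dissipation rate is $2\nu\|S(\bfu)\|^2$.

\begin{thm}\label{thmfixed}
Let $0<\eta<1$, and consider on $(\TT^3,g_\eta)$ the divergence-free force
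\[
 \bff=(\cos s-\cos2s)\,\rmd\theta.
\]
There exist $C,D_1>0$ such that, for every sufficiently small $\nu>0$, equation \eqref{nsemanifold} has a smooth solution with
\[
 \|\bfu_\nu\|_{L^\infty}\leq C,\qquad2\nu\|S(\bfu_\nu)\|^2\geq D_1.
\]
\end{thm}

\begin{proof}
Condition \eqref{hypGR} holds, and $\gamma=(\sin s-\frac12\sin2s)/(\pi\eta)$ satisfies \eqref{defgamma}. We take $\tau,\kappa,N$ and $c_*=\varphi(s)\cos Y$ from Section \ref{secneutral}, now with $\iota=0$. Multiplying $\bfu$ and $\nu$ by a positive constant multiplies the force by its square. We may therefore take $\bff=\tau\gamma'\,\rmd\theta$.

\smallskip
\noindent\textbf{Step 1: Flows independent of $\theta$.}

Put $B=1/(GR)$. The metric has determinant one, so $u^s=\partial_y\psi$ and $u^y=-\partial_s\psi$, with any $u_\theta(s,y)$, define a divergence-free field. Let
\[
 W=\partial_yu_s-\partial_su_y=G\partial_y^2\psi+\partial_s(B\partial_s\psi).
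\]
We use the identities
\begin{align*}
 (\nabla_\bfu\bfu)_i&=u^j(\partial_ju_i-\partial_iu_j)+\tfrac12\partial_i|\bfu|^2,\\
 2(\operatorname{div}S(\bfu))_i&=\nabla^j(\partial_ju_i-\partial_iu_j)+2\operatorname{Ric}_{ij}u^j.
\end{align*}
The Ricci tensor depends only on $s$, and it is diagonal because the reflections in $y$ and in $\theta$ are isometries. Write $\rho_1=2\operatorname{Ric}_{ss}$ and $\rho_2=2\operatorname{Ric}_{yy}$. The first two components of \eqref{nsemanifold} say that $e_s\,\rmd s+e_y\,\rmd y$ is exact, where
\begin{align*}
 e_s&=u^yW-R^{-1}u_\theta\partial_su_\theta-\nu G\partial_y(RW)-\nu\rho_1u^s,\\
 e_y&=-u^sW-R^{-1}u_\theta\partial_yu_\theta+\nu B\partial_s(RW)-\nu\rho_2u^y.
\end{align*}
Since $\partial_\theta$ is a Killing field and $2S_{j\theta}=R\,\partial_j(u_\theta/R)$, the third component is
\begin{equation}\label{swirl}
 u^s\partial_su_\theta+u^y\partial_yu_\theta=\nu\operatorname{div}\big(R\,\nabla(u_\theta/R)\big)+\tau\gamma'.
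\end{equation}
We take $\psi$ odd and $u_\theta$ even in $y$. Then $e_y$ is odd in $y$, and exactness amounts to
\begin{equation}\label{exact}
 \partial_ye_s-\partial_se_y=0,\qquad\int_{\TT^2}e_s\;\rmd s\,\rmd y=0.
\end{equation}

\smallskip
\noindent\textbf{Step 2: The scaled system.}

Let $1/\eps$ be the integer part of $(\kappa/\nu)^{1/2}$. Then $\nu=k\eps^2$, with $k\to\kappa$ as $\nu\to0$. Put $Y=y/\eps$. For a small parameter $\delta>0$, we look for
\[
 \psi=my+\eps\delta\,a(s,Y),\qquad u_\theta=\Gamma(s)+\delta\,q(s,Y),
\]
with $a$ odd in $Y$, $q$ even in $Y$, and $\av q=0$. Let
\[
 \Dcal_\eps h=G\partial_Y^2h+\eps^2\partial_s(B\partial_sh),\qquad\mathcal E_\eps h=GR\,\partial_Y^2h+\eps^2\partial_s\big(RG^{-1}\partial_s(h/R)\big),
\]
and $\{a,h\}=\partial_Ya\,\partial_sh-\partial_sa\,\partial_Yh$. We use $\omega=\Dcal_\eps a$ as an unknown in place of $a$, so that $W=\delta\omega/\eps$.

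The first condition in \eqref{exact} and the part of \eqref{swirl} with zero mean in $Y$ become
\begin{align}
 &m\partial_s\omega-k\Dcal_\eps(R\omega)+(1/R)'(\Gamma+\delta q)\partial_Yq+\delta\{a,\omega\}\label{sys1}\\
 &\hspace{45mm}-k\eps^2\big(\rho_1\partial_Y^2a+\eps^2\partial_s(\rho_2\partial_sa)\big)=0,\notag\\
 &m\partial_sq-k\mathcal E_\eps q+\Gamma'\partial_Ya+\delta\big(\{a,q\}-\av{\{a,q\}}\big)=0.\label{sys2}
\end{align}
The mean of \eqref{swirl} can be integrated in $s$, because $\av{\{a,q\}}=\partial_s\av{q\,\partial_Ya}$. With a constant of integration $b$, it reads
\begin{equation}\label{sys3}
 m\Gamma-k\eps^2RG^{-1}(\Gamma/R)'+\delta^2\av{q\,\partial_Ya}-\tau\gamma-b=0.
\end{equation}
The second condition in \eqref{exact} is
\begin{equation}\label{sys4}
 \oint\left(\tfrac12(1/R)'\big(\Gamma^2+\delta^2\av{q^2}\big)-\delta^2\av{\omega\,\partial_sa}-k\eps^2m\rho_1\right)=0.
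\end{equation}
We add the normalization
\begin{equation}\label{sys5}
 N\big((\partial_Y^{-1}\omega,q)-c_*\big)=0,
\end{equation}
which is a single real equation, by parity.

The unknown is $x=(\omega,q,\Gamma,m,b)$, with the norm
\[
 \|x\|_\eps=\|\omega\|_{X_\eps}+\|q\|_{X_\eps}+\|\Gamma\|_{H^3}+\eps^2\|\Gamma\|_{H^4}+|m|+|b|.
\]
The left-hand sides of \eqref{sys1}--\eqref{sys5} define a map $\Phi_{\eps,\delta,k}$ with values in
\[
 Z_{\mathrm{odd}}\times Z_{\mathrm{even}}\times H^3(\TT)\times\RR\times\RR.
\]
Estimate \eqref{elliptic} controls $a$, $\partial_Y^2a$ and $\eps^2\partial_s^2a$ by $\omega$, in every $H^n$. Hence $\Phi_{\eps,\delta,k}$ is a polynomial map of degree two, whose coefficients are bounded uniformly for small $\eps$, $\delta$ and $|k-\kappa|$.

Let $x_*=(\partial_Yc_{*,1},\,c_{*,2},\,\tau\gamma,\,1,\,0)$. For $\eps=\delta=0$ and $k=\kappa$, equations \eqref{sys1} and \eqref{sys2} are equivalent to $L_{m,\Gamma}c=0$, where $c=(\partial_Y^{-1}\omega,q)$. Also, $\oint(1/R)'\gamma^2=0$ by parity. Thus $x_*$ solves this limiting system. Since $x_*$ is smooth,
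\begin{equation}\label{approx}
 \|\Phi_{\eps,\delta,k}(x_*)\|\leq C(\eps^2+\delta+|k-\kappa|).
\end{equation}

\smallskip
\noindent\textbf{Step 3: The limiting linearization is injective.}

Let $\dot x$ solve the linearization at $x_*$ of the limiting system. From \eqref{sys3}, we have $\dot\Gamma=\dot b-\dot m\tau\gamma$. Then \eqref{sys4} and \eqref{defgamma} give
\[
 0=\oint(1/R)'\,\tau\gamma\,\dot\Gamma=-\tau\dot b.
\]
So $(\dot m,\dot\Gamma)$ is tangent to the curve $(m,\tau\gamma/m)$. Along this curve, $\Lambda=\sigma(\tau/m^2)-\sigma(\tau)/m$. Lemma \ref{lemneutral} yields
\[
 0=\dot\Lambda=\big(\sigma(\tau)-2\tau\sigma'(\tau)\big)\dot m,
\]
and $\dot m=0$ by \eqref{choicetau}. What remains is $L\dot c=0$ and $N(\dot c)=0$. Hence $\dot x=0$.

\smallskip
\noindent\textbf{Step 4: Uniform invertibility.}

Let $T_\eps$ be the derivative of $\Phi_{\eps,0,\kappa}$ at $x_*$. Its principal parts in the first three equations are
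\[
 \partial_s\dot\omega-\kappa\Dcal_\eps(R\dot\omega),\qquad\partial_s\dot q-\kappa\mathcal E_\eps\dot q,\qquad\dot\Gamma-\kappa\eps^2RG^{-1}(\dot\Gamma/R)'.
\]
For small $\eps>0$, these are isomorphisms with uniformly bounded inverses. For the first two, this is Lemma \ref{lemparabolic}. For the third, take the $H^3$ inner product with $\dot\Gamma$; the first-order term contributes only $O(\eps^2)\|\dot\Gamma\|_{H^3}^2$, and the equation itself then bounds $\eps^2\|\dot\Gamma\|_{H^4}$. The other terms are compact for fixed $\eps$, and there are two scalar unknowns and two scalar equations. Thus $T_\eps$ has index zero. Estimating first $\dot\Gamma$, and then $\dot\omega$ and $\dot q$, we get
\begin{equation}\label{apriori}
 \|\dot x\|_\eps\leq C\big(\|T_\eps\dot x\|+\|\dot\omega\|_{H^2}+\|\partial_Y\dot q\|_{H^2}+|\dot m|+|\dot b|\big).
\end{equation}

Suppose that $\|\dot x_\eps\|_\eps=1$ and $T_\eps\dot x_\eps\to0$ along a sequence $\eps\to0$. A subsequence converges weakly in $X_0\times X_0\times H^3\times\RR^2$, and $\Dcal_\eps^{-1}\dot\omega_\eps$ converges weakly to the solution of $G\partial_Y^2\dot a=\dot\omega$. Passing to the limit in distributions, we find a solution of the system of Step 3. The weak limit is therefore zero. By compactness, the right-hand side of \eqref{apriori} tends to zero, which is a contradiction. So $T_\eps$ is invertible for small $\eps$, with a uniform bound on its inverse.

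\smallskip
\noindent\textbf{Step 5: Conclusion.}

The derivative of $\Phi_{\eps,\delta,k}$ at $x_*$ differs from $T_\eps$ by $O(\delta+|k-\kappa|)$ in norm. By \eqref{approx} and Lemma \ref{lemquadratic}, for all small $\eps$, $\delta$ and $|k-\kappa|$, the system has a solution with
\[
 \|x-x_*\|_\eps\leq C(\eps^2+\delta+|k-\kappa|).
\]
The component $\varphi_2$ is not identically zero, since otherwise $\varphi_1$ would be a nonzero periodic solution of $\varphi_1'=-\kappa GR\varphi_1$. We fix $\delta>0$ so small that
\[
 \|\partial_Yq\|\geq\tfrac12\|\partial_Yc_{*,2}\|>0
\]
for all small $\nu$.

The resulting velocity solves \eqref{nsemanifold}, and it is smooth by elliptic regularity. The profiles of its components are bounded in $H^2(\TT^2)$, so it is bounded uniformly in $\nu$. Finally, $2|S|^2\geq4g^{yy}g^{\theta\theta}S_{y\theta}^2=G(\partial_yu_\theta)^2$, and therefore
\[
 2\nu\|S(\bfu_\nu)\|^2\geq2\pi k\delta^2\int_{\TT^2}G\,(\partial_Yq)^2\;\rmd s\,\rmd Y.
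\]
The right-hand side is bounded away from zero as $\nu\to0$.
\end{proof}

\begin{rmk}
The constants in Theorem \ref{thmfixed} depend on $\eta$, and \eqref{hypGR} fails at $\eta=0$. We do not know whether the force in Theorem \ref{thmflat} can be made independent of $\nu$.
\end{rmk}

\section{Optimality of the Doering--Foias bound}

We return to the setting of Section \ref{secsss}. Apply Theorem \ref{thmflat} in a ball contained in $\Omega$. In the periodic case, $\bfu_\nu$ and $\bff_\nu$ have zero mean, because $\bfu_\nu$ is divergence free and $\bfu_\nu$ and $p_\nu$ have compact support in the ball.

Let $\mathcal P_\nu$ be the set of Foias--Prodi stationary statistical solutions with viscosity $\nu$ and force $\bff_\nu$. The best constant in the inequality $D\leq\beta U^3$ is
\[
 \beta(\nu)=\sup_{\mu\in\mathcal P_\nu}\frac{D(\mu)}{U(\mu)^3}.
\]

\begin{thm}\label{thmoptimal}
In every smooth bounded domain with no-slip boundary conditions, and on $\TT^3$, the $C^\infty$-convergent family of steady forces $\bff_\nu$ satisfies
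\[
 0<\frac{D_0}{U_0^3}\leq\liminf_{\nu\to0}\beta(\nu)\leq\limsup_{\nu\to0}\beta(\nu)<\infty.
\]
\end{thm}

\begin{proof}
For the lower bound, take the Dirac measure at $\bfu_\nu$.

The upper bound is the argument of \cite{DF}. Let $\mu\in\mathcal P_\nu$. In \eqref{liouville}, choose $\Psi$ equal to $(\bfu,\bfv)$ near the support of $\mu$, with $\bfv$ from Theorem \ref{thmflat}. This gives
\[
 (\bff_\nu,\bfv)\leq\nu\|\Delta\bfv\|\,U(\mu)+\|\nabla\bfv\|_{L^\infty}U(\mu)^2.
\]
The left-hand side tends to $D_0>0$. Hence $U(\mu)\geq U_1$ for small $\nu$, with $U_1>0$ independent of $\mu$ and $\nu$. By \eqref{meanenergy},
\[
 D(\mu)\leq\|\bff_\nu\|\,U(\mu)\leq\|\bff_\nu\|\,U_1^{-2}\,U(\mu)^3.\qedhere
\]
\end{proof}

Let $\bfF_\nu$ be the Navier--Stokes vector field with viscosity $\nu$ and force $\bff_\nu$. The right-hand side of \eqref{minimax} inherits the lower bound.

\begin{cor}\label{corminimax}
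Let $\beta<D_0/U_0^3$, and let $K_\nu\subset H$ be any set that carries all the measures in $\mathcal P_\nu$. Then
\[
 \liminf_{\nu\to0}\ \inf_\Psi\ \sup_{\bfu\in K_\nu}\left\{(\bff_\nu,\bfu)-\beta\|\bfu\|^3+\av{\bfF_\nu(\bfu),\Psi'(\bfu)}\right\}\geq D_0-\beta U_0^3>0.
\]
This holds for cylindrical functionals $\Psi$, and for any larger class for which the duality product is defined.
\end{cor}

\begin{proof}
The set $K_\nu$ contains $\bfu_\nu$, and $\bfF_\nu(\bfu_\nu)=0$. Evaluate the expression in braces at $\bfu_\nu$, and use Theorem \ref{thmflat}.
\end{proof}

The solutions also have the constant energy flux that the statistical theory associates with an inertial range (see \cite[Chapter V]{FMRT}). On $\TT^3$, let $P_k$ be the projection onto the wavenumbers of length at most $k$. The energy flux through $k$ is $\Pi_k(\bfu)=((\bfu\cdot\nabla)\bfu,P_k\bfu)$.

\begin{cor}
If $\nu\to0$ and $k\to\infty$ with $\nu k^2\to0$, then $\Pi_k(\bfu_\nu)\to D_0$.
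\end{cor}

\begin{proof}
Testing the steady equation with $P_k\bfu_\nu$ gives $\Pi_k(\bfu_\nu)=(\bff_\nu,P_k\bfu_\nu)-\nu\|\nabla P_k\bfu_\nu\|^2$. Hence
\[
 |\Pi_k(\bfu_\nu)-(\bff_\nu,\bfu_\nu)|\leq k^{-1}\|\nabla\bff_\nu\|\|\bfu_\nu\|+\nu k^2\|\bfu_\nu\|^2\to0,
\]
while $(\bff_\nu,\bfu_\nu)\to D_0$.
\end{proof}

\end{document}
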